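\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vE}{\mathcal E}
\newcommand{\vH}{\mathcal H}
\newcommand{\vN}{\mathcal N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Control of the heat equation from hypersurfaces]{Control of the heat equation from curved hypersurfaces in tori and boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a flat torus or a rectangular box of any dimension $d\geq 2$, the heat equation is null controllable in arbitrarily short time from any piece of a real-analytic hypersurface which is not a cylinder, unless an eigenfunction vanishes there. This exception never occurs for algebraic hypersurfaces. For $d=2$ we prove the same criterion for all measures with power Fourier decay.
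\end{abstract}

\maketitle

\section{Introduction and statements}

Let $M$ be a flat torus of dimension $d\geq2$, or a rectangular box in $\R^d$ with Dirichlet or Neumann boundary conditions, and let $\sigma$ be a finite positive measure on $M$. The heat equation is \emph{observable} from $\sigma$ in time $T$ if
\begin{equation}\label{obs}
 \|e^{T\Delta}u\|_2\leq C_T\int_0^T\|e^{t\Delta}u\|_{L^2(\sigma)}\,dt,\qquad u\in L^2(M).
\end{equation}
By duality this amounts to \emph{null controllability}: for every $y_0\in L^2(M)$ there is $g\in L^\infty(0,T;L^2(\sigma))$ such that the solution of
\begin{equation}
 \partial_ty-\Delta y=g\,\sigma,\qquad y(0)=y_0
\end{equation}
vanishes at time $T$.

Observability in every time is known for open sets \cite{LR,FI} and for sets of positive measure \cite{AEWZ}. Following Burq and Moyano \cite{BM}, Green, Le Balc'h, Martin and Orsoni \cite{GLMO} proved it for all sets of Hausdorff dimension greater than $d-1$, with the supremum over the set in place of the $L^2(\sigma)$-norm. Logarithmic refinements are given in \cite{HWW,Xie}. No condition on size can include hypersurfaces, since \eqref{obs} fails on a nodal set. One can get around this by moving the hypersurface \cite{CZ}, or by observing the normal derivative as well \cite{GL}.

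For a fixed interior hypersurface and a single trace, the positive results in the literature that we know of concern products $\{a\}\times\omega$ \cite{Samb,GLMO}. They rest on Dolecki's Diophantine condition on the point $a$ \cite{Dol}. The authors of \cite{GLMO} ask whether algebraic curves can take the place of such points, and they record as open the case of a parabola in the unit square \cite[Question 3.14]{GLMO}.

For a single eigenfunction on the standard torus much more is known. Bourgain and Rudnick \cite{BR1} bounded its $L^2$-norm on a curved arc in $\TT^2$ from below, uniformly for large eigenvalues. In \cite{BR2} they showed that, in any dimension, an analytic hypersurface of non-zero Gauss--Kronecker curvature lies in the nodal set for only finitely many eigenvalues.

In this paper we use their method to settle the control problem for all analytic hypersurfaces other than cylinders. We call a connected hypersurface a \emph{cylinder} if its normal vectors do not span $\R^d$; in the plane this means a straight segment. Let $\vN\subset L^2(M)$ be the closed span of the eigenfunctions which vanish $\sigma$-almost everywhere.

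\begin{theorem}\label{thm 1}
Let $\Sigma\subset M$ be a connected real-analytic hypersurface of finite area which is not a cylinder, and let $\sigma$ be its surface measure. Then $\vN$ is finite-dimensional, and there are $C,K>0$ such that
\begin{equation}\label{main}
 \|e^{T\Delta}u\|_2\leq \exp(CT^{-K})\int_0^T\|e^{t\Delta}u\|_{L^2(\sigma)}\,dt
\end{equation}
for all $0<T\leq1$ and all $u\perp\vN$.
\end{theorem}

No control affects the $\vN$-component of the state. Hence, whatever the time $T$, the states that can be driven to zero are exactly those orthogonal to $\vN$. The piece $\Sigma$ may be as small as we like, and no arithmetic condition is imposed on $\Sigma$ or on the shape of $M$.

\begin{corollary}\label{cor}
If moreover $\Sigma$ lies in the zero set of a non-zero polynomial, then $\vN=0$, and the heat equation is null controllable from $\Sigma$ in every positive time.
\end{corollary}

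This applies to any piece of a sphere. In the plane it applies to any arc of any algebraic curve other than a line, and so answers the question about the parabola.

Cylinders have to be excluded. Take the Dirichlet problem on $(0,\pi)^d$ and $\Sigma=\{x_1=a\}$, where $a/\pi$ is irrational and $|\sin ka|\leq e^{-k^3}$ for infinitely many $k$. Then $\vN=0$, but the functions $\sin kx_1\prod_{j\geq2}\sin x_j$ violate \eqref{obs} for every $T$. We do not treat lines of irrational slope, about which \cite{GLMO} also asks.

In two dimensions neither analyticity nor a curve is needed.

\begin{theorem}\label{thm 2}
Let $d=2$. Suppose that $\sigma\geq\sigma_0$, where $\sigma_0$ is a non-zero positive measure with $|\widehat\sigma_0(n)|\ll|n|^{-\kappa}$ for some $\kappa>0$. Then the conclusions of Theorem~\ref{thm 1} hold.
\end{theorem}

This covers every $C^2$ arc which is not straight (with $\kappa=1/2$, by van der Corput's lemma), and Salem sets of arbitrarily small positive dimension.

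The two classical methods do not apply here directly. The moment method \cite{FR} would separate the eigenspaces in time, but already for the square the reciprocals of the distinct eigenvalues have a divergent sum. The method of \cite{LR} needs a lower bound on $\Sigma$ for all sums of eigenfunctions, whereas an infinite-dimensional space of such sums vanishes on the curve $\cos x_1+\cos x_2=1$. We use time only to isolate a short window of eigenvalues. Inside the window we follow \cite{BR1}: the frequencies fall into well-separated clusters, oscillation along $\Sigma$ decouples the clusters, and each cluster is handled directly. For Theorem~\ref{thm 1} we also take from \cite{BR2} the use of complex points of $\Sigma$ and of reflections. Both have to be adapted to thick shells and to exponentially small errors.

\section{A criterion for observability}

The Dirichlet (Neumann) eigenfunctions of a box are those eigenfunctions of the torus with doubled sides which are odd (even) in each variable. We may therefore work on a torus $\TT$, with characters $e^{in\cdot x}$, where $n$ runs over a lattice $\Lambda\subset\R^d$. Fix a closed subspace $\vH\subset L^2(\TT)$, spanned by eigenfunctions, in which no non-zero eigenfunction vanishes $\sigma$-almost everywhere. It is enough to prove \eqref{main} for $u\in\vH$.

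Write $\|f\|_\sigma=\|f\|_{L^2(\sigma)}$, and let $\vH_\mu$ be the part of $\vH$ with eigenvalues at most $\mu$. Note that $\|f\|_\infty\ll\mu^{d/4}\|f\|_2$ on $\vH_\mu$.

That estimates on spectral windows can imply parabolic observability was shown by Duyckaerts and Miller \cite{DM}. The following variant allows the window to depend on the function. Its last step is the iteration of \cite{LR}, in the form given by Miller \cite{Mil}.

\begin{proposition}\label{criterion}
Let $0<\gamma<1$. Suppose that for all large $\mu$ and every $f\in\vH_\mu$ there is a polynomial $p$ such that
\begin{equation}\label{hyp}
 \deg p\leq\mu^\gamma,\qquad \max_{[0,\mu]}|p|\leq1,\qquad \|p(-\Delta)f\|_\sigma\geq \exp(-\mu^\gamma)\|f\|_2 .
\end{equation}
Then \eqref{main} holds for $u\in\vH$.
\end{proposition}

\begin{proof}
Put $\beta=(1-\gamma)/2$ and $\tau=\mu^{-\beta}$, so that $\mu^\gamma\log\mu=o(\mu\tau)$. Given $f\in\vH_\mu$, let $Y(t)$ be the Taylor polynomial of $e^{t\Delta}f$ of degree $J=\lceil e^2\mu\tau\rceil$. For large $\mu$,
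\begin{equation}\label{taylor}
 \|e^{t\Delta}f-Y(t)\|_\sigma\leq e^{-\mu\tau}\|f\|_2,\qquad 0\leq t\leq\tau .
\end{equation}
Markov's inequality on $[0,\tau]$ gives $\max\|Y'\|_\sigma\leq2J^2\tau^{-1}\max\|Y\|_\sigma$, and hence also $\max\|Y\|_\sigma\leq 8J^2\tau^{-1}\int_0^\tau\|Y\|_\sigma$. Therefore
\[
 \|\Delta^kf\|_\sigma=\|Y^{(k)}(0)\|_\sigma\leq(8J^2/\tau)^{k+1}\int_0^\tau\|Y\|_\sigma\,dt,\qquad k\leq J .
\]
Markov's inequality also gives $|p^{(k)}(0)|\leq(2\mu)^k$. By \eqref{hyp} we get $\|f\|_2\leq \exp(O(\mu^\gamma\log\mu))\int_0^\tau\|Y\|_\sigma$. Absorbing the error \eqref{taylor},
\begin{equation}\label{low}
 \|f\|_2\leq e^{\mu\tau/10}\int_0^\tau\|e^{t\Delta}f\|_\sigma\,dt .
\end{equation}

Now let $u\in\vH$, $u(t)=e^{t\Delta}u$ and $s\geq0$. For $t\geq s+\tau$, the part of $u(t)$ with eigenvalues above $\mu$ is uniformly $O(\tau^{-d/4}e^{-\mu\tau/2}\|u(s)\|_2)$. Applying \eqref{low} to the projection of $u(s+\tau)$ on $\vH_\mu$, we find
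\[
 e^{-\mu\tau/10}\|u(s+2\tau)\|_2-e^{-\mu\tau/3}\|u(s)\|_2\leq\int_s^{s+2\tau}\|u(t)\|_\sigma\,dt .
\]
Use this with $\mu_j=2^j\mu_0$, $\tau_j=\mu_j^{-\beta}$ and $s=t_{j+1}$, where $t_j=2\sum_{i\geq j}\tau_i$. Since $\mu_{j+1}\tau_{j+1}/10\leq\mu_j\tau_j/3$, the sum over $j\geq 0$ telescopes, and
\[
 \|u(t_0)\|_2\leq e^{\mu_0\tau_0/10}\int_0^{t_0}\|u(t)\|_\sigma\,dt .
\]
As $t_0$ is a constant multiple of $\mu_0^{-\beta}$, this is \eqref{main} for small $T$, with $K=(1-\beta)/\beta$. The remaining $T$ follow by monotonicity.
\end{proof}

\section{The two-dimensional case: proof of Theorem~\ref{thm 2}}

We may assume that $\kappa\leq 1$ and that $\sigma_0$ has mass one. If $|\widehat\sigma_0(n)|=1$ for some $n\neq0$, then the same holds for all multiples of $n$, contrary to the decay. Hence $|\widehat\sigma_0(n)|\leq1-\delta_0$ for all non-zero $n\in\Lambda$, with $\delta_0>0$.

The first lemma is the argument of \cite{BR1}. That any power decay suffices for it was noted in \cite{BGSZ}.

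\begin{lemma}\label{pairs}
There is $c_0>0$ with the following property. Let $\vE\subset\Lambda$ have at most $c_0R^\kappa$ points, none of which is within distance $R$ of two others. Then $\|f\|_\sigma^2\geq\frac12\delta_0\|f\|_2^2$ for all $f$ with frequencies in $\vE$.
\end{lemma}

\begin{proof}
Expand $\int|f|^2d\sigma_0$. The diagonal gives $\|f\|_2^2$. Distinct frequencies at distance at most $R$ contribute at most $(1-\delta_0)\|f\|_2^2$ in absolute value. The rest is $O(R^{-\kappa}\#\vE\,\|f\|_2^2)$.
\end{proof}

For an interval $I$ put $\vE(I)=\{n\in\Lambda:|n|^2\in I\}$, and let $3I$ be the concentric interval of three times the length. We show that Lemma~\ref{pairs} applies to all very short intervals and to most intervals of length a small power of $\mu$.

\begin{lemma}\label{short}
Let $E$ be large, and let $I\ni E$ have length at most $E^{-6}$. Then no point of $\vE(I)$ is within $E^{1/8}$ of two others, and $\#\vE(I)\ll_\epsilon E^\epsilon$.
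\end{lemma}

\begin{proof}
For non-zero $l\in\Lambda$, the second divided differences of $j\mapsto|n+jl|^2$ equal $|l|^2\gg1$. So no three points of $\vE(I)$ are collinear. If $n,n+\xi_1,n+\xi_2\in\vE(I)$ are distinct and $|\xi_i|\leq R=E^{1/8}$, then the $\xi_i$ are independent and $|n\cdot\xi_i|\ll R^2$. Cramer's rule gives $|n|\ll R^3$, which is false. (This is Jarn\'ik's argument \cite{Jar}.)

Identify $\Lambda$ with $\Z^2$ and write $|n|^2=Q(n)$. If $\#\vE(I)>4$, there are three pairwise non-proportional points $n^{(i)}\in\vE(I)$. The conditions $q(n^{(i)})=1$ form a linear system for a binary quadratic form $q$. Its determinant $D=\pm\prod_{i<j}\det(n^{(i)},n^{(j)})$ is a non-zero integer of size $O(E^3)$, and $Dq$ is integral. The form $Q/E-q$ is $O(E^{-7})$ at the three points, so by Cramer's rule its coefficients are $O(E^{-5})$. Thus $q$ is positive definite, and $|Dq(n)-D|\ll E^{-1}$ on $\vE(I)$, which forces $q(n)=1$ there.

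Write $|D|q(n)=an_1^2+bn_1n_2+cn_2^2$, so that $a\ll E^2$. For $n\in\vE(I)$, the number $2an_1+bn_2+n_2\sqrt{b^2-4ac}$ is an integer of norm $4a|D|$ in an imaginary quadratic field. The number of these is at most six times the number of divisors of $4a|D|$, hence $O(E^\epsilon)$.
\end{proof}

\begin{lemma}\label{correlation}
For $\mu\geq2$ and $W\geq1$, the number of pairs $n,m\in\Lambda$ with $|n|^2,|m|^2\leq2\mu$ and $\big||n|^2-|m|^2\big|\leq W$ is $O(\mu W\log^2\mu)$.
\end{lemma}

\begin{proof}
There are $O(\mu)$ pairs with $n=\pm m$. For the others write $n-m=ju$ and $n+m=kv$, with $u,v$ primitive and $j,k\geq1$. Then $|u\cdot v|\leq W$.

A symmetric convex set of area $A$ contains $O(1+A)$ primitive vectors: unless they are all parallel, consecutive ones span non-overlapping triangles of area $\gg1$. Suppose $|u|\asymp U$ and $|v|\asymp V$, with $U\leq V$ say. Each $u$ then allows $O(VW/U)$ vectors $v$. This gives $O(UVW)$ pairs $(u,v)$, each with $O(\mu/UV)$ choices of $(j,k)$. Now sum over dyadic $U$ and $V$.
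\end{proof}

\begin{lemma}\label{cover}
Let $\alpha=\kappa/10$ and let $\mu$ be large. The eigenvalues in $[0,\mu]$ can be covered by $k_0\ll\mu^{1-\alpha/2}\log^2\mu$ intervals $I_k=[E_k-\ell_k,E_k+\ell_k]$, with $0\leq E_k\leq\mu$ and $\mu^{-7}\leq\ell_k\leq\mu$, such that $\|f\|_\sigma\gg\|f\|_2$ whenever $f\in\vH$ has spectrum in some $3I_k$.
\end{lemma}

\begin{proof}
Cut $[0,\mu]$ into equal intervals $I$ of length $W\asymp\mu^{\alpha/2}$. Call $I$ regular if $\vE(3I)$ has at most $\mu^\alpha$ points and these are more than $\mu^{1/8}$ apart. Since $\alpha<\kappa/8$, Lemma~\ref{pairs} applies to $\vE(3I)$ for regular $I$. We keep all the regular intervals.

By Lemma~\ref{correlation}, the intervals failing the first condition account for at most
\[
 \mu^{-\alpha}\sum_I(\#\vE(3I))^2\ll\mu^{1-\alpha/2}\log^2\mu
\]
lattice points. For fixed $l\neq0$, the inequality $\big||n+l|^2-|n|^2\big|\leq3W$ confines $n$ to a strip of width $O(W)$, so it has $O(\mu^{1/2}W)$ solutions with $|n|^2\leq2\mu$. Summing over $|l|\leq\mu^{1/8}$, we see that $O(\mu^{3/4}W)$ intervals fail the second condition. Those among them which satisfy the first account for $O(\mu^{3/4+3\alpha/2})=O(\mu^{1-\alpha/2})$ points.

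Cover each eigenvalue $E$ in an irregular interval by $[E-\mu^{-7},E+\mu^{-7}]$. If $E$ exceeds a constant $E_*$, Lemmas~\ref{pairs} and \ref{short} give the required bound. Otherwise the tripled interval contains no other eigenvalue. The bound then holds because $\|\cdot\|_\sigma$ is a norm on each of the finitely many eigenspaces in $\vH_{E_*}$.
\end{proof}

Lemmas~\ref{pairs} and \ref{short} also show that $\vN$ is finite-dimensional. It remains to verify \eqref{hyp}. Let $m=\lceil\log\mu\rceil$ and
\[
 q_k(x)=\frac{(x-E_k)^2+\ell_k^2}{2\mu^2},\qquad G=\prod_{k\leq k_0}q_k^m .
\]
On $[0,\mu]$ we have $\frac12\mu^{-16}\leq q_k\leq1$. So for $f\in\vH_\mu$ the function $g=G(-\Delta)f$ satisfies
\[
 \|g\|_2\geq\exp(-O(k_0\log^2\mu))\|f\|_2 .
\]
Choose $k$ so that the part of $g$ with spectrum in $I_k$ has norm at least $k_0^{-1/2}\|g\|_2$, and put
\[
 r(x)=\big(q_k(E_k)/q_k(x)\big)^m,\qquad p=rG .
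\]
Then $p$ is a polynomial of degree at most $2k_0m$, with $0\leq p\leq1$ on $[0,\mu]$. Moreover $r\geq2^{-m}$ on $I_k$, and $r\leq10^{-m}$ outside $3I_k$. Splitting $p(-\Delta)f=r(-\Delta)g$ into the parts with spectrum inside and outside $3I_k$, we obtain from Lemma~\ref{cover}
\[
 \|p(-\Delta)f\|_\sigma\geq\big(c\,2^{-m}k_0^{-1/2}-C\mu^{1/2}10^{-m}\big)\|g\|_2\gg2^{-m}k_0^{-1/2}\|g\|_2,
\]
because $5^m\geq\mu^{3/2}$ and $k_0\leq\mu$. Thus \eqref{hyp} holds with $\gamma=1-\alpha/3$, and Theorem~\ref{thm 2} follows.

\section{The higher-dimensional case}

We turn to Theorem~\ref{thm 1}, for any $d\geq2$. For $0<\delta<\frac12$, call a trigonometric polynomial $f=\sum_{n\in\Lambda}a_ne^{in\cdot x}$ \emph{$(\lambda,\delta)$-admissible} if
\begin{equation}\label{adm}
 |a_n|\leq\exp\big(-\lambda^{1-\delta}\big||n|-\lambda\big|\big)\ \text{ for all }n,\qquad \|f\|_\sigma\leq\exp(-\lambda^{3/2}).
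\end{equation}
The condition becomes stronger as $\delta$ decreases. The main step is:

\begin{proposition}\label{core}
There is $\delta>0$ such that, for all large $\lambda$, every $(\lambda,\delta)$-admissible $f$ has $|a_n|\leq\exp(-\lambda^\delta)$ for all $n$.
\end{proposition}

\subsection{Lattice points near spheres}

In a thick shell the clusters are no longer of bounded size. What we need is a scale at which the cluster of a given point is much smaller than its distance from the rest of the shell. The next lemma is a variant of Jarn\'ik's theorem and of \cite[\S2]{BR2}. Write $\Pi_V$ for the orthogonal projection on $V$, and set $B=(2d+2)^{d+1}$.

\begin{lemma}\label{cluster}
Let $n_0\in\Lambda$ and $H_0\geq2$. There are $H\in[H_0,H_0^B]$ and a subspace $V\subset\R^d$ with $|\Pi_Vn_0|\ll\sqrt H$, such that every $n\in\Lambda$ with
\begin{equation}\label{near}
 |n-n_0|\leq H,\qquad\big||n|^2-|n_0|^2\big|\leq H
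\end{equation}
satisfies $n-n_0\in V$ and $|n-n_0|\ll\sqrt H$. The implied constants depend only on $\Lambda$.
\end{lemma}

\begin{proof}
Let $H_{j+1}=H_j^{2d+2}$. Let $V_j$ be spanned by the vectors $n-n_0$ for which \eqref{near} holds with $H_j$ in place of $H$. These spaces increase, so $V_j=V_{j+1}$ for some $0\leq j\leq d$. Take $V=V_j$ and $H=H_{j+1}$.

The space $V$ has a basis of lattice vectors $\xi$ with $|\xi|\leq H_j$ and $|n_0\cdot\xi|\leq H_j^2$. They span a parallelepiped of volume $\gg1$, so the vectors of the dual basis have length $O(H_j^{d-1})$. Hence $|\Pi_Vn_0|\ll H_j^{d+1}=\sqrt H$. If $n$ satisfies \eqref{near}, then $\xi=n-n_0\in V$ and
\[
 |\xi+\Pi_Vn_0|^2=|\Pi_Vn_0|^2+|n|^2-|n_0|^2\ll H .\qedhere
\]
\end{proof}

\subsection{Exponential sums on the complexified hypersurface}

We use the standard propagation of smallness for holomorphic functions. Let $\mathcal U\subset\C^k$ be open and connected, $\mathcal B\Subset\mathcal U\cap\R^k$ a real ball and $\mathcal K\subset\mathcal U$ compact. Then there are $C>0$ and $0<\theta<1$ such that
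\begin{equation}\label{prop small}
 \sup_{\mathcal K}|g|\leq C\|g\|_{L^2(\mathcal B)}^\theta\big(\sup_{\mathcal U}|g|\big)^{1-\theta}
\end{equation}
for all bounded holomorphic $g$ on $\mathcal U$. (Cauchy's estimate for $\nabla g$ reduces the $L^2$-norm to a supremum. One then applies the two-constants theorem in each variable, followed by a chain of three-circle inequalities.)

After lifting to $\R^d$ and rotating the coordinates, a piece $\Sigma'$ of $\Sigma$ is the graph $x_d=h(x')$ over a ball. We may assume that $h$ extends to a bounded holomorphic function on the complex ball of the same radius. Let $\Sigma^\C$ be the graph of this extension, and let $\Phi(z)=z_d-h(z')$. By analyticity, the normals of $\Sigma'$ still span $\R^d$.

An admissible $f$ is $O(e^{C\lambda})$ on any bounded subset of $\C^d$. By \eqref{adm} and \eqref{prop small}, on any fixed compact subset of $\Sigma^\C$ we therefore have
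\begin{equation}\label{small on C}
 |f|\leq e^{-\lambda}\qquad\text{for large }\lambda .
\end{equation}

Call a unit vector $v$ \emph{good} if there is $\delta>0$ such that, for all large $\lambda$, every $(\lambda,\delta)$-admissible $f$ has $|a_n|\leq\exp(-\lambda^\delta)$ for all $n\neq0$ with $\big|n/|n|-v\big|<\delta$. This property persists when $\delta$ is decreased, so the good vectors form an open set. For a unit vector $\nu$ let $R_\nu v=v-2(v\cdot\nu)\nu$.

\begin{lemma}\label{key}
Let $x_0\in\R^d$, let $v$ be a unit vector, and suppose that $\zeta\mapsto\Phi(x_0+\zeta v)$ has a simple zero $\zeta_0$. Then $v$ is good in each of the following cases:

{\rm a)} $\Im\zeta_0<0$;

{\rm b)} $\zeta_0=0$ and $R_\nu v$ is good, where $\nu$ is the unit normal to $\Sigma'$ at $x_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Choice of constants.} Let $y$ be near $0$ in the complexification of $v^\perp$, and let $w$ be a real unit vector near $v$. The implicit function theorem gives points
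\[
 Z(y)=x_0+y+\zeta(y,w)\,w\in\Sigma^\C,\qquad\zeta(0,v)=\zeta_0,
\]
with $\zeta$ analytic. Let $\mathcal L$ be the derivative of $Z$ in $y$ at $y=0$, $w=v$. The real map $\Re\mathcal L$ sends $v^\perp$ onto a hyperplane transverse to $v$. Denote its unit normal by $\nu$; in case b) this is the normal in the statement.

Let $\delta_1<\frac12$ be a constant which shows that $R_\nu v$ is good in case b), and let $\delta_1=\frac14$ in case a). Put $\epsilon=\frac1{10}\min(\delta_1,|\nu\cdot v|)$. By compactness there is $c_1>0$ with the following property. For every unit vector $\xi$ at distance at least $\epsilon$ from both $\pm\nu$, some real unit vector $\omega\in v^\perp$ has $\xi\cdot\Re\mathcal L\omega\geq2c_1$.

Next choose $0<\rho\leq\epsilon$ so small that the following hold for $|y|\leq4\rho$ and $|w-v|\leq\rho$. The points $Z(y)$ stay in a compact subset of $\Sigma^\C$, and $\|D_yZ-\mathcal L\|\leq c_1$. For real $y$, the bounded function $\tau(y)=-\Im\zeta(y,w)$ is at least $\frac12|\Im\zeta_0|$ in case a); it is zero in case b). Finally put
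\[
 \delta=\min\big(\rho/2,\ \delta_1/(8B)\big).
\]
From now on $\lambda$ is large, and all constants are independent of $\lambda$, $f$ and $n_0$.

\emph{Step 2: Splitting the sum.} Let $f$ be $(\lambda,\delta)$-admissible and let $\big|n_0/|n_0|-v\big|<\delta$. We may assume that $\big||n_0|-\lambda\big|\leq\lambda^{2\delta-1}$, since otherwise \eqref{adm} already bounds $a_{n_0}$. Apply Lemma~\ref{cluster} with $H_0=\lambda^{\delta_1/B}$, so that
\[
 \lambda^{8\delta}\leq H\leq\lambda^{\delta_1}.
\]
Put $N=H^{3/4}$, $n_\perp=n_0-\Pi_Vn_0$ and $w=n_\perp/|n_\perp|$. Then $w\perp V$, $|w-v|\leq\rho$ and $|n_\perp|=\lambda+O(H/\lambda)$. We use this $w$ in $Z(y)$.

Throughout write $\xi=n-n_0$, and let
\[
 F(z)=e^{-in_0\cdot z}f(z)=\sum_na_ne^{i\xi\cdot z}.
\]
For real $y$ we have $|e^{i\xi\cdot Z(y)}|=e^{\tau(y)\,\xi\cdot w}$ and $|e^{-in_0\cdot Z(y)}|\leq1$. Hence, by \eqref{small on C},
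\begin{equation}\label{F}
 |F(Z(y))|\leq e^{-\lambda}.
\end{equation}
Split $F=P+F_1+F_2$. Here $P$ contains the terms satisfying \eqref{near}, $F_1$ those with $\big||n|^2-|n_0|^2\big|>H$, and $F_2$ the remaining $O(\lambda^d)$ terms.

By Lemma~\ref{cluster}, $P$ is constant in the direction $w$, so that $P(Z(y))=P(x_0+y)$. The lemma also gives $|P|\leq e^{C\sqrt H}$ on bounded subsets of $\C^d$. The mean value of $P$ over $\TT$ is $a_{n_0}$.

The terms of $F_1$ have $\big||n|-\lambda\big|\geq H/(6\lambda)$, and $\xi\cdot w\leq\big||n|-\lambda\big|+1$. So \eqref{adm} gives, for real $y$,
\begin{equation}\label{F1}
 |F_1(Z(y))|\ll\lambda^d\exp(-H\lambda^{-\delta}/24)\ll e^{-N}.
\end{equation}

The terms of $F_2$ have $|\xi|>H$ and $2\xi\cdot n_\perp=-|\xi|^2+O(H+|\xi|\sqrt H)$. Thus, uniformly,
\begin{equation}\label{curv}
 \xi\cdot w=-(1+o(1))\frac{|\xi|^2}{2\lambda}.
\end{equation}
In particular $\Im(\xi\cdot Z(y))\geq0$ for real $y$.

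\emph{Step 3: The stationary terms of $F_2$.} Suppose that $\hat\xi=\xi/|\xi|$ is within $\epsilon$ of $\pm\nu$. Then $|\hat\xi\cdot w|\geq\frac12|\nu\cdot v|$, and \eqref{curv} gives $|\xi|=-(2+o(1))\lambda\,\hat\xi\cdot w$.

In case a) it follows that $\xi\cdot w\leq-c\lambda$, so $|e^{i\xi\cdot Z(y)}|\leq e^{-c'\lambda}$ for real $y$. In case b) it follows that $n=\lambda(R_{\hat\xi}w+o(1))$. The direction of $n$ is then within $5\epsilon+o(1)<\delta_1$ of $R_\nu v$, and so $|a_n|\leq\exp(-\lambda^{\delta_1})$. In both cases, for real $y$,
\begin{equation}\label{stat}
 |a_ne^{i\xi\cdot Z(y)}|\leq e^{-N}.
\end{equation}

\emph{Step 4: The non-stationary terms of $F_2$.} For every other term there is a real unit vector $\omega\in v^\perp$ with $\Re\,\partial_\omega(\xi\cdot Z(y))\geq c_1|\xi|$ for all complex $|y|\leq4\rho$. The function $b(y)=\overline{P(x_0+\bar y)}$ is entire. We claim that
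\begin{equation}\label{nonstat}
 \int_{y\in v^\perp,\ |y|\leq2\rho}e^{-Ny\cdot y}\,b(y)\,e^{i\xi\cdot Z(y)}\,dy\ll e^{C\sqrt H-\rho^2N}.
\end{equation}
Fix a smooth function $0\leq\psi\leq\rho$, supported in $|y|<2\rho$ and equal to $\rho$ for $|y|\leq\rho$. Deform the contour by $y\mapsto y+i\psi(y)\omega$. On the new contour $\Im(\xi\cdot Z)\geq c_1H\psi$, and the Gaussian has modulus $e^{-N|y|^2+N\psi^2}$. Since $N=o(H)$, the integrand is
\[
 \ll \exp\big(C\sqrt H-N|y|^2-\tfrac12c_1H\psi(y)\big).
\]
This proves \eqref{nonstat}: use the last term for $|y|\leq\rho$ and the middle term for $|y|>\rho$.

\emph{Step 5: The cluster.} Evaluate $P=F-F_1-F_2$ at $Z(y)$, multiply by $e^{-N|y|^2}\overline{P(x_0+y)}$ and integrate. By \eqref{F}, \eqref{F1}, \eqref{stat} and \eqref{nonstat},
\[
 \int_{|y|\leq2\rho}e^{-N|y|^2}|P(x_0+y)|^2\,dy\ll\lambda^de^{C\sqrt H-\rho^2N}.
\]
As $\sqrt H+\log\lambda=o(N)$, we deduce that
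\[
 \int_{|y|\leq\rho/2}|P(x_0+y)|^2\,dy\leq e^{-\rho^2N/2}.
\]
Now $P$ is constant along $w$, and $w\cdot v\geq\frac12$. Hence $\|P\|_{L^2(\mathcal B)}\ll e^{-\rho^2N/4}$, where $\mathcal B\subset\R^d$ is the ball of radius $\rho/8$ about $x_0$. Apply \eqref{prop small} with $\mathcal K$ a closed fundamental domain of $\TT$ and $\mathcal U$ a large ball. This gives
\[
 |a_{n_0}|\leq\sup_\TT|P|\leq e^{C\sqrt H-cN}\leq e^{-\sqrt H}\leq\exp(-\lambda^\delta).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{core}}

Since $\Sigma'$ is not flat, it has a point $x_1$ and a unit tangent vector $v$ such that $\Phi(x_1+\zeta v)=b\zeta^2+O(\zeta^3)$ with $b\neq0$. For $x_0=x_1+(0,\dots,0,bt^2)$ we get
\[
 \Phi(x_0+\zeta v)=b(t^2+\zeta^2)+O(\zeta^3).
\]
By Rouch\'e's theorem this has a simple zero near $-it$ when $t>0$ is small. So $v$ is good, by Lemma~\ref{key}\,a).

By Lemma~\ref{key}\,b), the set of good vectors is invariant under $R_\nu$ for every normal $\nu$ of $\Sigma'$. (If $v\cdot\nu=0$, then $R_\nu v=v$ and there is nothing to prove.) Its complement is closed, and so is invariant under the closure $\mathcal G\subset O(d)$ of the group generated by these reflections.

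Fix one normal $\nu_1$. The function $\nu(x)\cdot\nu_1$ is analytic and non-constant on $\Sigma'$. So the points at which the angle between $\nu(x)$ and $\nu_1$ is an irrational multiple of $\pi$ are dense. We can therefore complete $\nu_1$ to a basis $\nu_1,\dots,\nu_d$ of $\R^d$ using normals at such points. The powers of $R_{\nu_1}R_{\nu_j}$ are dense among the rotations of the plane spanned by $\nu_1$ and $\nu_j$. Thus the Lie algebra of $\mathcal G$ contains $\nu_1\wedge\nu_j$ for all $j$, and hence $\nu_1\wedge x$ for all $x\in\R^d$. It follows that $\mathcal G$ is transitive on the sphere.

Since one vector is good, all are. By compactness a single $\delta$ serves for all directions. The coefficient $a_0$ is bounded directly by \eqref{adm}. \qed

\subsection{Proof of Theorem~\ref{thm 1}}

Take $\delta$ from Proposition~\ref{core}. Take $\lambda_0$ so large that, for $\lambda\geq\lambda_0$, admissible polynomials have all coefficients less than $1/15$ in modulus. An eigenfunction with eigenvalue $\lambda^2$ which vanishes on $\Sigma$ becomes admissible when its largest coefficient is scaled to $1$. So $\lambda<\lambda_0$, and $\vN$ is finite-dimensional.

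To verify \eqref{hyp} we use a polynomial version of the classical product of sinc functions. For odd $m$, the function $q_m(x)=\sin(m\arcsin x)/(mx)$ is an even polynomial of degree $m-1$. It satisfies $q_m(0)=1$, and $|q_m(x)|\leq\min(1,1/(m|x|))$ on $[-1,1]$.

Let $\mu=L^2$ be large and let $D=\lceil L^{2-\delta}\rceil$. Let $m_j$ be the least odd integer which is at least $eD/j$, and put $S=\prod_{j=1}^Dq_{m_j}^2$. Then $S$ is even, $S(0)=1$ and $\deg S\ll D\log D$. The factors with $j\leq D|x|$ are at most $e^{-2}$, so
\[
 0\leq S(x)\leq e^{2-2D|x|},\qquad|x|\leq1 .
\]

Let $f\in\vH_\mu$ be non-zero. Scale it so that its largest Fourier coefficient has modulus $1$; then $\|f\|_2\ll L^{d/2}$. Say this coefficient is at $n_*$, and put $\lambda=|n_*|\leq L$. Define a polynomial $p$ by
\[
 p(r^2)=\frac1{2e^2}\Big(S\Big(\frac{r-\lambda}{2L}\Big)+S\Big(\frac{r+\lambda}{2L}\Big)\Big).
\]
Then $p(\lambda^2)>1/15$, and
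\[
 0\leq p(r^2)\leq\exp(-L^{1-\delta}|r-\lambda|),\qquad0\leq r\leq L .
\]
So $g=p(-\Delta)f$ satisfies the first condition in \eqref{adm} and has a coefficient of modulus greater than $1/15$.

If $\lambda\geq\lambda_0$, then $g$ is not admissible, and hence $\|g\|_\sigma>\exp(-\lambda^{3/2})\geq\exp(-\mu^{3/4})$.

If $\lambda<\lambda_0$, the component of $g$ with eigenvalue $\lambda^2$ lies in one of finitely many eigenspaces in $\vH$, so its $L^2(\sigma)$-norm is $\gg1$. The other components add up to $O(L^d\exp(-cL^{1-\delta}))$ uniformly. Hence $\|g\|_\sigma\gg1$.

In both cases \eqref{hyp} holds with $\gamma=1-\delta/4$, and Proposition~\ref{criterion} completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor}}

We show that distinct exponentials $e^{i\xi\cdot x}$, $\xi\in\R^d$, are linearly independent on $\Sigma'$. This is a simple case of Ax's theorem \cite{Ax}, and we include the usual argument. The function $h$ is algebraic, so the field $\mathbb K=\C(x',h)$ is closed under differentiation.

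Suppose that $\sum_{j=1}^kc_je^{i\xi_j\cdot x}=0$ on $\Sigma'$, with distinct $\xi_j$, non-zero $c_j\in\mathbb K$ and $k\geq 2$ minimal. We may assume that $c_1=1$ and $\xi_1=0$. Differentiation in $x'$ gives shorter relations, which must be trivial. So $c_2e^{i\xi_2\cdot x}$ is constant on $\Sigma'$.

Therefore both $\ell=\xi_2\cdot x$ and $e^{i\ell}$ belong to $\mathbb K$. Moreover $\ell$ is non-constant, because $\Sigma'$ does not lie in a hyperplane. Restricting $x'$ to a generic line, we find that $e^{iz}$ is an algebraic function of $z$, which is false. Hence no eigenfunction vanishes on $\Sigma$. \qed

\begin{thebibliography}{99}

\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang and C. Zhang, \emph{Observability inequalities and measurable sets}, J. Eur. Math. Soc. 16 (2014), 2433--2475.

\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.

\bibitem{BR1} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces}, C. R. Math. Acad. Sci. Paris 347 (2009), 1249--1253.

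\bibitem{BR2} J. Bourgain and Z. Rudnick, \emph{On the nodal sets of toral eigenfunctions}, Invent. Math. 185 (2011), 199--237.

\bibitem{BGSZ} N. Burq, P. Germain, M. Sorella and H. Zhu, \emph{Trace and observability inequalities for Laplace eigenfunctions on the torus}, arXiv:2507.16599.

\bibitem{BM} N. Burq and I. Moyano, \emph{Propagation of smallness and control for heat equations}, J. Eur. Math. Soc. 25 (2023), 1349--1377.

\bibitem{CZ} C. Castro and E. Zuazua, \emph{Unique continuation and control for the heat equation from an oscillating lower dimensional manifold}, SIAM J. Control Optim. 43 (2004/05), 1400--1434.

\bibitem{Dol} S. Dolecki, \emph{Observability for the one-dimensional heat equation}, Studia Math. 48 (1973), 291--305.

\bibitem{DM} T. Duyckaerts and L. Miller, \emph{Resolvent conditions for the control of parabolic equations}, J. Funct. Anal. 263 (2012), 3641--3673.

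\bibitem{FR} H. O. Fattorini and D. L. Russell, \emph{Exact controllability theorems for linear parabolic equations in one space dimension}, Arch. Rational Mech. Anal. 43 (1971), 272--292.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GL} J. Galkowski and M. L\'eautaud, \emph{Control from an interior hypersurface}, Trans. Amer. Math. Soc. 373 (2020), 3177--3233.

\bibitem{GLMO} A. W. Green, K. Le Balc'h, J. Martin and M.-A. Orsoni, \emph{On the dimension of observable sets for the heat equation}, arXiv:2407.20954.

\bibitem{HWW} S. Huang, G. Wang and M. Wang, \emph{Observability inequality, log-type Hausdorff content and heat equations}, arXiv:2411.11573.

\bibitem{Jar} V. Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. 24 (1926), 500--518.

\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

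\bibitem{Mil} L. Miller, \emph{A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups}, Discrete Contin. Dyn. Syst. Ser. B 14 (2010), 1465--1485.

\bibitem{Samb} E. H. Samb, \emph{Internal null-controllability of the $N$-dimensional heat equation in cylindrical domains}, C. R. Math. Acad. Sci. Paris 353 (2015), 925--930.

\bibitem{Xie} S. Xie, \emph{Observability inequalities for heat equations with critical log-type Hausdorff content}, arXiv:2612.09649.

\end{thebibliography}

\end{document}
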